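\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\def\O{\mathcal{O}}
\def\P{\mathscr{P}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}

\begin{document}

\title[A tame--wild dichotomy in mixed characteristic]{A tame--wild dichotomy for algebras, orders and representations of posets in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

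\keywords{tame--wild dichotomy, matrix problem, lattice over an order, tiled order, representation of a poset, Birkhoff's problem}

\begin{abstract}
This paper extends Drozd's tame--wild dichotomy to algebras over a complete discrete valuation ring with algebraically closed residue field, in particular to algebras which contain no field. We show that the indecomposable modules over an algebra of finite length, and the indecomposable lattices over an order, either lie in finitely many one-parameter families in each size, or contain the classification of pairs of matrices over the residue field.\\

We also give two applications to representations of posets. Birkhoff's problem on subgroups of $p^6$-bounded abelian groups is tame. A tiled order is tame if and only if its poset contains none of Nazarova's six posets, whatever the valuation ring.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
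Representations of posets were introduced by Nazarova and Roiter \cite{NR}, and Simson extended them to socle-projective modules over incidence algebras \cite{Sim93}. For posets of types $\mathbb A$ and $\mathbb D$, these categories have been realized by diagonals of polygons, which links them with cluster algebras \cite{SS,BSS}. A model of this kind presupposes that the indecomposable objects can be listed. Over an algebraically closed field, the limit of what can be listed is given by Drozd's theorem: a finite-dimensional algebra is either tame or wild, and not both \cite{Dr80,CB88}. Drozd and Greuel proved the same for lattices over orders which contain such a field \cite{DG}, and Nazarova determined the tame posets \cite{Naz}.\\

The main applications of posets, recalled in \cite{SS}, concern lattices over orders and abelian groups. The natural base ring there is $\mathbb Z_p$, and no base field is available. Finite type has been studied in this generality. Zavadskij and Kirichenko characterized the tiled orders of finite type by means of an infinite poset \cite{ZK}, and Crawley-Boevey adapted matrix reductions to artinian rings \cite{CB93}. Beyond finite type, tameness and wildness have been established case by case, as for group rings in \cite{Die}, or under the assumption that there is a coefficient field, as in \cite{Sim00}. To our knowledge, no general dichotomy was known. Birkhoff's problem \cite{Bir} of classifying the subgroups of $p^m$-bounded abelian groups illustrates the gap. It is of finite type for $m\le5$ (see \cite{GKKP}) and wild for $m\ge7$ \cite{RS06}, but for $m=6$ tameness was proved only for the analogue over $k[t]$ \cite{RS08}.\\

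In this paper, we prove the dichotomy over every complete discrete valuation ring $\O$ with algebraically closed residue field. Theorem \ref{main} treats matrix problems, and Theorem \ref{orders} treats algebras of finite length and orders in separable algebras. The results are new when $\O$ has mixed characteristic. They apply to finite rings and to $\mathbb Z_p$-orders after extension of scalars to the Witt vectors of $\overline{\mathbb F}_p$; we do not treat residue fields which are not algebraically closed. We then compare $\O$ with $k[[t]]$. In Corollary \ref{birkhoff} we deduce that Birkhoff's problem is tame for $m=6$. In Theorem \ref{tiled} we obtain the tame counterpart of the criterion of Zavadskij and Kirichenko. One implication of this last theorem uses the covering theorem of Drozd and Ovsienko \cite{DO}, which is not needed elsewhere.\\

We follow the reduction algorithm of \cite{Dr80,CB88}, in a form close to \cite{GNRSV,Ser}, and the four operations in Section \ref{stages} are the classical ones. The classical proof keeps track of a free bocs over the base field, and this is what is missing over $\O$. We replace freeness by a weaker property, namely that the radical morphisms are the image of a right exact functor of the parameters. This property survives every reduction, and it suffices to detect wildness. The passage from lattices to matrices goes back to \cite{GR,DG}, and the comparison with $k[[t]]$ is modelled on Geiss's degeneration theorem \cite{Gei}.\\

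The paper is organized as follows. Section \ref{prel} fixes the definitions of tameness and wildness. In Section \ref{stages}, we introduce stages and their reductions. Section \ref{dich} contains the proof of the dichotomy, and Section \ref{posets} the applications to posets.

\section{Preliminaries}\label{prel}
Throughout, $\O$ is a complete discrete valuation ring with uniformizer $\pi$, field of fractions $K$ and algebraically closed residue field $k$. For $\lambda\in k$, we denote by $[\lambda]\in\O$ the constant $\lambda$ if $\O=k[[\pi]]$, and the Teichm\"uller representative in mixed characteristic. A bar denotes reduction modulo $\pi$, and $\otimes$ is taken over $\O$. The ring $\O$ acts centrally on all algebras and bimodules. A \emph{lattice} over an $\O$-algebra is a module which is free of finite rank over $\O$.

\subsection{Matrix problems}
A \emph{matrix problem} is a pair $(\Gamma,B)$, where $\Gamma$ is an $\O$-algebra and $B$ is a $\Gamma$-bimodule, both of finite length over $\O$. For finitely generated projective right $\Gamma$-modules, we put $B(P,P')=\Hom_\Gamma(P,P'\otimes_\Gamma B)$. An \emph{object} is a pair $(P,w)$ with $w\in B(P,P)$. A \emph{morphism} $(P,w)\to(P',w')$ is a map $f\in\Hom_\Gamma(P,P')$ with $fw=w'f$. The \emph{size} $|P|$ of an object is the number of indecomposable summands of $P$.

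\begin{example}\label{bipartite}
If $\Gamma=\Gamma_1\times\Gamma_2$ and $B$ is a $\Gamma_2$-$\Gamma_1$-bimodule, then the objects are the $\Gamma_1$-linear maps $P_1\to P_2\otimes_{\Gamma_2}B$. Consider the incidence algebra of a finite poset over $\O/\pi^m$. Let $\Gamma_1$ and $\Gamma_2$ be its corners at the maximal and at the remaining points, and let $B$ be the corner between them. For $m=1$, this is the matrix problem by which socle-projective modules are classified in \cite{Sim93}.
\end{example}

\subsection{Tame and wild}
A \emph{family} of objects over an $\O$-algebra $R$ is a pair $X=(P,w)$ with $w\in B(P,P)\otimes R$. Each left $R$-lattice $V$ gives a \emph{member} $X(V)=(P\otimes V,w_V)$, where $w_V$ is the image of $w$ in $B(P,P)\otimes\End_\O(V)$.

We use two variants. If $\Lambda$ is an algebra of finite length, a family of right $\Lambda$-modules is a finitely presented right $\Lambda\otimes R$-module $X$, and $X(V)=X\otimes_RV$. If $\Lambda$ is an order, a family of $\Lambda$-lattices is a finitely generated submodule $X\subseteq L\otimes R$ containing $\pi^mL\otimes R$, for some lattice $L$ and some $m$. Then $X(V)$ is the image of $X\otimes_RV$ in $L\otimes V$. In these cases, size means length and rank, respectively.

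An algebra $R=\O[x,h^{-1}]$ with $h\in\O[x]$ and $\bar h\neq0$ is called \emph{rational}. Its \emph{Jordan blocks} are the lattices
$$J_r(\lambda)=\O[x]/(x-[\lambda])^r,\qquad r\ge1,\quad \bar h(\lambda)\ne0.$$
If $V,V'$ are direct sums of Jordan blocks, then
\begin{equation}\label{lift}
\Hom_R(V,V')/\pi\Hom_R(V,V')=\Hom_{\bar R}(\bar V,\bar V').
\end{equation}
Indeed, both sides vanish for blocks with different eigenvalues, and $\Hom_R(J_r(\lambda),J_s(\lambda))$ has the same standard basis over $\O$ as over $k$.

\begin{definition}\label{tamewild}
Each of the three categories above is called
\begin{itemize}
\item[(a)] \emph{tame} if for every $d$ there are finitely many families $X_i$ over rational algebras such that every indecomposable of size at most $d$ is isomorphic to some $X_i(J_r(\lambda))$;
\item[(b)] \emph{wild} if there is a family $F$ over the free algebra $\O\langle x,y\rangle$ such that $F(M)\cong F(M')$ implies $\bar M\cong\bar M'$, and $F(M)$ is indecomposable whenever $\bar M$ is.
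\end{itemize}
\end{definition}

Every finite-dimensional $k\langle x,y\rangle$-module is of the form $\bar M$. If $\O=k[[\pi]]$, one can take $M=\bar M\otimes_k\O$, which gives the usual notion of wildness.

\subsection{Counting parameters}
We identify $\O/\pi^m$ with $k^m$ by means of the \emph{digits} $c_i$ of $\sum_i[c_i]\pi^i$. The digits of a sum or a product are polynomials in the digits of the arguments, or in their $p$-power roots in mixed characteristic (compare \cite{Gre}). Hence a subset of an $\O$-module of finite length which is defined by a first-order condition is constructible, and has a dimension. For a matrix problem, we put
$$\iota(P)=\dim\{(w,f)\in B(P,P)\times\End P\mid fw=wf\}-\dim\End P .$$

\begin{lemma}\label{count}
If a matrix problem is tame, then $\iota(P)\le|P|$ for all $P$. If $F=(P,w)$ is a wild family, then $\iota(P^n)\ge n^2$ for all $n$. None of the categories in Definition \ref{tamewild} is both tame and wild.
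\end{lemma}
\begin{proof}
Let $Y_e\subseteq B(P,P)$ be the set of objects whose endomorphism ring, and hence whose automorphism group, has dimension $e$. Then $\iota(P)=\max_e(\dim Y_e+e)-\dim\Aut P$.

In the tame case, $B(P,P)$ is covered by the images of finitely many maps $\Aut P\times T\to B(P,P)$, where $T\subseteq k^s$ with $s\le|P|$ records the eigenvalues of the indecomposable summands. Nonempty fibres over $Y_e$ have dimension at least $e$. This gives the first bound.

In the wild case, lift each pair of matrices $y\in k^{2n^2}$ entrywise to a lattice $M_y$. The $y$ for which $F(M_y)$ lies in a given isomorphism class form a set of dimension at most $n^2$. Choose $e$ such that $T=\{y\mid F(M_y)\in Y_e\}$ has dimension $2n^2$, where $Y_e$ is now formed for $P^n$. The fibres of $\Aut P^n\times T\to Y_e$ have dimension at most $n^2+e$. This gives the second bound.

Finally, isomorphism between members of given families is a constructible relation in all three categories. For lattices this follows from Maranda's theorem that a lattice over an order in a separable algebra is determined by its reduction modulo a fixed power of $\pi$ \cite[\S30]{CR}. Suppose that the category is tame and wild. The size of $F(M_y)$ is at most $Cn$ for a constant $C$, so its isomorphism class is determined by finitely many discrete choices and at most $Cn$ eigenvalues. Hence $2n^2\le n^2+Cn$ for all $n$, which is absurd.
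\end{proof}

\section{Stages of a matrix problem}\label{stages}
In this section, we fix a matrix problem $(\Gamma,B)$. A stage records a part of an object which is already in normal form, together with the part which remains to be reduced.

\subsection{Stages}
A \emph{base} is a finite product $R=\prod_aR_a$ in which each $R_a$ is $\O$ or a rational algebra. The indices $a$ are called \emph{points}, and they are \emph{discrete} or \emph{rational} accordingly. Let $\cJ(R)$ be the category of $R$-lattices $V=\bigoplus V_a$ such that $V_a$ is a direct sum of Jordan blocks at each rational point.

Put $S_{ab}=R_a\otimes R_b$. An \emph{$S$-module} $M$ is a collection of finitely generated $S_{ab}$-modules $M_{ab}$. For $V,V'\in\cJ(R)$, its \emph{evaluation} is
$$M[V,V']=\bigoplus_{a,b}M_{ab}\otimes_{S_{ab}}\Hom_\O(V_a,V'_b),$$
where $R_a$ acts by precomposition and $R_b$ by postcomposition. Evaluation is right exact, and it sends $\bar S_{ab}$ to $\Hom_k(\bar V_a,\bar V'_b)$. We call $M$ \emph{layered} if each $M_{ab}$ has a finite filtration with factors $\bar S_{ab}$.

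\begin{lemma}\label{layered}
\begin{itemize}
\item[(a)] If $M'\subseteq M$ and $M/M'$ is layered, then $M'[V,V']\to M[V,V']$ is injective.
\item[(b)] If $M$ is layered and $m\in M_{ab}$ satisfies $m\otimes h=0$ for all $V$, $V'$ and $h$, then $m=0$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $\operatorname{Tor}_1^{S_{ab}}(\bar S_{ab},\Hom_\O(V_a,V'_b))$ is the kernel of $\pi$ on a free $\O$-module, so it vanishes. This proves (a). For $\bar S_{ab}$, part (b) says that a regular function which vanishes at all points is zero. The general case follows by induction, using (a).
\end{proof}

Let $X=(P_a,w_a)_a$ consist of a family over each $R_a$, with $P_a\neq0$. We write $X(V)=\bigoplus_aX_a(V_a)=(P_V,w_V)$ and
$$H_{ab}=\Hom_\Gamma(P_a,P_b)\otimes S_{ab},\qquad G_{ab}=B(P_a,P_b)\otimes S_{ab}.$$
Then $H[V,V']=\Hom_\Gamma(P_V,P_{V'})$ and $G[V,V']=B(P_V,P_{V'})$. The map
$$\delta f=fw_V-w_{V'}f$$
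is the evaluation of an $S$-linear map $\delta:H\to G$. Each $\varphi\in\Hom_R(V,V')$ gives a map $1\otimes\varphi:P_V\to P_{V'}$ with $\delta(1\otimes\varphi)=0$.

Let $N\to H$ be a map of $S$-modules. Let $\cN(V,V')$ be the image of $N[V,V']$ in $H[V,V']$, and put
$$\cA(V,V')=\{1\otimes\varphi+n\mid \varphi\in\Hom_R(V,V'),\ n\in\cN(V,V')\}.$$
We assume the following condition.
\begin{itemize}
\item[(S1)] $\cN$ is closed under composition, some power of $\cN$ is zero, and $1\otimes\varphi\in\cN$ if and only if $\bar\varphi=0$.
\end{itemize}
Then $\cA$ is a category, and $1\otimes\varphi+n\mapsto\bar\varphi$ is a full functor to $\bar R$-modules with kernel $\cN$, by \eqref{lift}.

A functor $U$ from $\cA$ to $k$-vector spaces is \emph{regular} if $U(V)=\bigoplus_aU_a\otimes_{R_a}V_a$ for free $\bar R_a$-modules $U_a$ of finite rank, if $1\otimes\varphi$ acts through $\varphi$, and if $\cN$ acts through an $S$-linear map $N\to U^\vee\otimes U$. Here $U^\vee\otimes U'$ denotes the $S$-module with components $\Hom_{\bar R_a}(U_a,\bar R_a)\otimes_kU'_b$. Its evaluation is $\Hom_k(U(V),U'(V'))$.

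Let $D\subseteq G$ be a submodule with $G/D$ layered. By Lemma \ref{layered}, $\cD(V,V')=D[V,V']$ is a submodule of $B(P_V,P_{V'})$. For $\beta\in\cD(V,V)$, we put $X(V,\beta)=(P_V,w_V+\beta)$.

\begin{definition}
The tuple $\Sigma=(R,X,N,D)$ is a \emph{stage} if (S1) and the following conditions hold.
\begin{itemize}
\item[(S2)] $\delta$ maps $N$ into $D$.
\item[(S3)] Every morphism $X(V,\beta)\to X(V',\beta')$ lies in $\cA(V,V')$.
\item[(S4)] There is a filtration $D=D_0\supset\dots\supset D_l=0$ whose evaluations $\cD_i$ are stable under composition with $\cA$ on both sides. For each $i$, there are regular functors $U,U'$ and an isomorphism $D_i/D_{i+1}\cong U^\vee\otimes U'$ whose evaluation commutes with both actions of $\cA$.
\end{itemize}
The stage \emph{covers} the objects isomorphic to some $X(V,\beta)$. It is \emph{terminal} if $D=0$.
\end{definition}

\begin{example}\label{initial}
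Take one discrete point for each indecomposable projective $P_a$, and put $w_a=0$, $N_{ab}=\rad(P_a,P_b)$ and $D=G$. Since $k$ is algebraically closed, a simple bimodule evaluates at $(P,P')$ to $\Hom_k(P\otimes_\Gamma T,P'\otimes_\Gamma T')$ for simple left modules $T,T'$. The functors $V\mapsto P_V\otimes_\Gamma T$ are regular for any $X$ and $N$. Hence a composition series of $B$ gives (S4), and we obtain a stage which covers all objects.
\end{example}

The following lemma selects the next block to be reduced.

\begin{lemma}\label{block}
If $D\ne0$, there are points $a,b$ and a surjection $\rho:D\to\bar S_{ab}$, zero on the other components, with the following properties.
\begin{itemize}
\item[(a)] For $f=1\otimes\varphi+n\in\cA$ and $\beta\in\cD$, we have $\rho(f\beta)=\bar\varphi_b\,\rho(\beta)$ and $\rho(\beta f)=\rho(\beta)\,\bar\varphi_a$.
\item[(b)] $D'=\ker\rho$ satisfies (S4), and $G/D'$ is layered.
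\end{itemize}
\end{lemma}
\begin{proof}
Write $D/D_1=U^\vee\otimes U'\neq0$. We claim that some $U_a$ contains a nonzero element annihilated by $N$. Let $0\ne u\in U_a$, and suppose that $\nu u\ne0$ for some $\nu\in N_{ac}$. Write $\nu u=\sum_ig_i\otimes u_i$ with $g_i\in\bar R_a$ linearly independent and $0\ne u_i\in U_c$. Then $\nu\otimes h$ sends $u\otimes v$ to $\sum_iu_i\otimes h(g_iv)$. If $V_a$ is a sum of sufficiently many distinct blocks $J_1(\lambda)$, we can choose $v$ such that the vectors $g_iv$ are independent in $\bar V_a$. Varying $h$, we obtain
$$u_1\otimes V'_c\subseteq\cN(V,V')(u\otimes V_a)\quad\text{for all }V'.$$
Now replace $u$ by $u_1$ and repeat. The process stops because $\cN$ is nilpotent, and this proves the claim.

As $\bar R_a$ is a principal ideal domain, we may assume that $u$ spans a direct summand $U_0$ of $U_a$. The transposed argument gives a point $b$ and a summand $U'_1\subset U'$ with $U'/U'_1\cong\bar R_b$ and $NU'\subseteq U'_1$. The functors $U_0$, $U/U_0$ and $U'_1$ are regular. Let $\rho$ be restriction to $U_0$ followed by projection to $U'/U'_1$. Then (a) holds, and $D'/D_1$ has a filtration with factors $U_0^\vee\otimes U'_1$ and $(U/U_0)^\vee\otimes U'$.
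\end{proof}

We fix $a,b,\rho,D'$ as in the lemma, and $\beta_0\in D_{ab}$ with $\rho(\beta_0)=1$. Consider the ideal
$$I=\rho\delta(N_{ab})\subseteq\bar S_{ab}.$$
Then $\rho\delta(\cN(V,V'))=I\cdot\Hom_k(\bar V_a,\bar V'_b)$. A morphism $f=1\otimes\varphi+n$ from $X(V,\beta)$ to $X(V',\beta')$ satisfies $\delta f+f\beta=\beta'f$, and therefore
\begin{equation}\label{basic}
\rho\delta(n)+\bar\varphi_b\,\rho(\beta)=\rho(\beta')\,\bar\varphi_a .
\end{equation}

\subsection{Reductions}
Deleting points from a stage clearly gives a stage. The next proposition provides four further operations. We write $\ell(V)$ for the length of $\cD(V,V)$, and define the \emph{norm}
$$\|V\|=2\ell(V)+\sum_{c\ \mathrm{rational}}\rk V_c .$$

\begin{proposition}\label{reduce}
In each of the following cases there is a stage $\Sigma^\#$ which covers only objects covered by $\Sigma$.
\begin{itemize}
\item[(a)] $I=\bar S_{ab}$.
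\item[(b)] $I=0$, and $a\ne b$ are discrete.
\item[(c)] $I=0$, and $a=b$ is discrete.
\item[(d)] An integer $d$ and a finite set of eigenvalues at each rational point are given.
\end{itemize}
In cases (a)--(c), every $X(V,\beta)$ with $V_a,V_b\ne0$ is isomorphic to some $X^\#(V^\#,\beta^\#)$ with $\|V^\#\|<\|V\|$. In case (d), the same holds whenever $|P_V|\le d$ and $V$ has one of the given eigenvalues. Moreover, in case (d), deleting the new discrete points leaves the localization of $\Sigma$ away from these eigenvalues.
\end{proposition}

\begin{proof}
\textbf{Case (a).} Keep $R$ and $X$, replace $D$ by $D'$, and replace $N_{ab}$ by the kernel of the surjection $\rho\delta:N_{ab}\to\bar S_{ab}$. By right exactness,
$$\cN^\#(V,V')=\{n\in\cN(V,V')\mid\rho\delta(n)=0\}.$$
This contains $\cN^2$, by Lemma \ref{block}(a) and the Leibniz rule, and it contains every $1\otimes\varphi$ with $\bar\varphi=0$. Thus (S1) holds. Conditions (S2) and (S4) are clear, and (S3) follows from \eqref{basic}.

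Given $\beta\in\cD(V,V)$, choose $n\in\cN$ with $\rho\delta(n)=-\rho(\beta)$. Then $f=1+n$ is an isomorphism from $X(V,\beta)$ to $X(V,\beta^\#)$, where $\beta^\#=(\delta n+f\beta)f^{-1}$, and $\rho(\beta^\#)=0$. The length $\ell(V)$ drops by $\rk V_a\cdot\rk V_b$.\\

The other cases involve a change of base. Let $R^\#$ be a base. Suppose that for each of its points $c$ we have an $R\otimes R^\#_c$-module $L^c=\bigoplus_eL^c_e$, with each $L^c_e$ free of finite rank over $R^\#_c$. Suppose also that $V^\circ=\bigoplus_cL^c\otimes_{R^\#_c}V_c$ lies in $\cJ(R)$ for all $V\in\cJ(R^\#)$. For an $S$-module $M$, put
$$M^\circ_{cc'}=\bigoplus_{e,e'}M_{ee'}\otimes_{S_{ee'}}\big(\Hom_{R^\#_c}(L^c_e,R^\#_c)\otimes L^{c'}_{e'}\big).$$
Then $M^\circ[V,V']=M[V^\circ,V'^\circ]$. This operation sends $\bar S_{ee'}$ to a free $\bar S^\#_{cc'}$-module. Hence it preserves layered modules and, as in Lemma \ref{layered}, inclusions with layered quotient. There is a family $X^\circ$ with $X^\circ(V)=X(V^\circ)$, whose associated modules are $H^\circ$ and $G^\circ$. Likewise, $U(V^\circ)$ is given by free $\bar R^\#_c$-modules for every regular functor $U$. At points which are not mentioned below, we take $L^c=R^\#_c=R_c$.\\

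\textbf{Cases (b) and (c).} In case (b), add a discrete point $c$ such that $L^c$ has rank one at $a$ and at $b$, and put $w^\#_c=(w_a\oplus w_b)+\beta_0$. In case (c), replace $a$ by a rational point $c$ with $L^c_a=R^\#_c=\O[x]$, and put $w^\#_c=w_a+x\beta_0$. In both cases, let $D^\#=(D')^\circ$. Then $X^\#(V)=X(V^\circ,\beta_V)$ for some $\beta_V\in\cD$, and $\rho(\beta_V)$ is a representation of the quiver with a single arrow $a\to b$.

Every representation of this quiver is isomorphic to some $\rho(\beta_V)$, by the rank normal form or the Jordan normal form. Such an isomorphism lifts to an invertible map $1\otimes\varphi$. Hence every $X(V,\beta)$ is isomorphic to some $X^\#(V^\#,\beta^\#)$. The length $\ell$ drops by $\rk V_a\cdot\rk V_b$. The total rank at rational points is unchanged in case (b) and grows by $\rk V_a$ in case (c). So the norm drops.

Let $\cA^\#(V,V')$ consist of those $1\otimes\varphi+n\in\cA(V^\circ,V'^\circ)$ for which $(\bar\varphi_a,\bar\varphi_b)$ is a morphism from $\rho(\beta_V)$ to $\rho(\beta_{V'})$. Since $I=0$, Lemma \ref{block}(a) gives $\delta^\#\cA^\#\subseteq\cD^\#$. By \eqref{basic}, $\cA^\#$ contains all morphisms between the objects $X^\#(V,\beta)$.\\

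\textbf{Case (d).} Localize each rational algebra so as to remove the given eigenvalues. For each removed eigenvalue $\lambda$ and each $r\le d$, add a discrete point $c$ with $L^c=J_r(\lambda)$. Put $X^\#=X^\circ$, $D^\#=D^\circ$ and $\cA^\#(V,V')=\cA(V^\circ,V'^\circ)$. Moving a Jordan block to a discrete point preserves $\ell$ and lowers the norm.\\

It remains to define $N^\#$ and check the axioms in cases (b)--(d). In each case $\cA^\#$ contains $\cN$, and the quotient $\cA^\#/\cN$ has the following properties. Between rational points, its morphisms are the $\bar R^\#$-linear maps. There are no nonzero morphisms between a rational and a discrete point. The rank one lattices at the discrete points are pairwise nonisomorphic, with finite-dimensional local endomorphism algebras.

Let $\cN^\#\supseteq\cN$ be the ideal of $\cA^\#$ obtained by adding the radical morphisms between discrete points. It is nilpotent, and $\cA^\#/\cN^\#$ consists of the $\bar R^\#$-linear maps. By \eqref{lift}, these all lift to maps $1\otimes\varphi$ with $\varphi$ linear over $R^\#$. Put $N^\#_{cc'}=N^\circ_{cc'}$ if $c$ or $c'$ is rational. If both are discrete, then $S^\#_{cc'}=\O$, and we let $N^\#_{cc'}$ be the value of $\cN^\#$ on the two rank one lattices. Then $N^\#$ gives rise to $\cN^\#$ and $\cA^\#$, so (S1) and (S3) hold. Condition (S2) follows from $\delta^\#\cA^\#\subseteq\cD^\#$ and Lemma \ref{layered}(b), applied to $G^\circ/D^\#$. Finally, (S4) is obtained by applying $M\mapsto M^\circ$ to the filtration of $D'$ or $D$. The functors remain regular, because between discrete points regularity only requires $\O$-linearity.
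\end{proof}

\section{The dichotomy}\label{dich}
In this section, we show that wildness is the only obstruction to continuing the reductions. We call the block $\rho$ \emph{critical} if $a$ or $b$ is rational and $I$ cannot be made the unit ideal by removing finitely many eigenvalues.

\begin{lemma}\label{critical}
If $\rho$ is critical, then there is a wild family whose members are covered by $\Sigma$ and have no direct summand of size one.
\end{lemma}
\begin{proof}
For an $\O\langle x,y\rangle$-lattice $M$, put $E_0=M^2$ and $E_1=\dots=E_5=M$. Let $z_i:E_i\to E_0$, for $1\le i\le5$, be the columns
$$\tbinom10,\quad\tbinom01,\quad\tbinom11,\quad\tbinom1x,\quad\tbinom1y .$$
Linear maps $C_i:\bar E_i\to\bar E'_i$ with $C_0\bar z_i=\bar z'_iC_i$ are all induced by a single homomorphism $\bar M\to\bar M'$. The same holds for the corresponding rows $E_0\to E_i$.

We shall construct $F(M)=X(V,\beta)$, where $V$ is a direct sum of lattices $J\otimes E_i$ with pairwise nonisomorphic indecomposables $J\in\cJ(R)$. The matrix of $\beta$ will be affine-linear in $x$ and $y$, so that $F$ is a family. A morphism $1\otimes\varphi+n:F(M)\to F(M')$ induces maps $\bar E_i\to\bar E'_i$ between the multiplicity spaces of the $J$, which we call its \emph{diagonal blocks}. We shall show that they come from one homomorphism $\bar M\to\bar M'$.

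This suffices. Diagonal blocks are compatible with composition, so $F(M)\cong F(M')$ implies $\bar M\cong\bar M'$. An endomorphism with zero diagonal blocks is nilpotent, so $F(M)$ is indecomposable if $\bar M$ is. Lastly, an idempotent endomorphism of $F(M)$ is conjugate in $\cA$ to $1\otimes\varphi$ for an idempotent $\varphi$, because $\cN$ is nilpotent and $\O$ is complete. If it is nonzero, then every $J$ occurs in the image of $\varphi$, so the summand has size at least six.\\

\textbf{Case 1.} Exactly one of $a,b$ is rational. Then $I=0$. Suppose that $a$ is rational; in the other case one uses the rows. Choose distinct eigenvalues $\lambda_1,\dots,\lambda_5$, and put $V_a=\bigoplus_iJ_1(\lambda_i)\otimes E_i$, $V_b=E_0$ and $\beta=\beta_0\otimes(z_1,\dots,z_5)$. Then \eqref{basic} is the required relation.\\

\textbf{Case 2.} Both $a$ and $b$ are rational, and possibly $a=b$. Let $\xi$ and $\eta$ be the two coordinates of $\bar S_{ab}$. The zero set of $I$ contains a curve, and hence a point $(\lambda,\mu)$ with a nonzero tangent vector. So there is an ideal $\mathfrak q\supseteq I$ with $\bar S_{ab}/\mathfrak q=k[t]/t^2$, containing $(\xi-\lambda)^2$ and $(\eta-\mu)^2$. Choose twelve distinct positive even integers with
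$$r_0<r_1<\dots<r_5,\qquad s_1<\dots<s_5<s_0 .$$
Let $V=V^1\oplus V^2$, where $V^1=\bigoplus_{i=0}^5J_{r_i}(\lambda)\otimes E_i$ lies at $a$ and $V^2=\bigoplus_{i=0}^5J_{s_i}(\mu)\otimes E_i$ lies at $b$.

The module $\Hom_k(\bar J_r(\lambda),\bar J_s(\mu))$ is isomorphic to $\bar S_{ab}/((\xi-\lambda)^r,(\eta-\mu)^s)$. A generator is the map which sends $(\xi-\lambda)^{r-1}$ to $1$ and the lower powers to $0$. With $\bar E=\bigoplus\bar E_i$, this identifies
$$\Hom_k(\bar V^1,\bar V'^2)/\mathfrak q=\Hom_k(\bar E,\bar E')\otimes_kk[t]/t^2 .$$
Choose $\beta=\beta_0\otimes h$, where $h:V^1\to V^2$ is a fixed lift of $1+tZ$, and the only nonzero blocks of $Z$ are $Z_{0i}=\bar z_i$.

Consider a morphism $1\otimes\varphi+n$. Precomposition with the component $\bar V^1\to\bar V'^1$ of $\bar\varphi$ acts on these quotients as a block matrix $A=A^0+tA^1$. Postcomposition with the component $\bar V^2\to\bar V'^2$ acts as a block matrix $C=C^0+tC^1$. The diagonal blocks of the morphism are the $A^0_{ii}$ and the $C^0_{ii}$. A map $\bar J_{r_i}\to\bar J_{r_j}$ with $r_j<r_i$ acts by a multiple of $(\xi-\lambda)^{r_i-r_j}$, and a map $\bar J_{s_i}\to\bar J_{s_j}$ with $s_j>s_i$ acts by a multiple of $(\eta-\mu)^{s_j-s_i}$. Therefore
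$$A_{ji}=0\ \text{ if }r_j<r_i,\qquad C_{ji}=0\ \text{ if }s_j>s_i .$$
The component of \eqref{basic} from $\bar V^1$ to $\bar V'^2$, taken modulo $\mathfrak q$, reads
$$C(1+tZ)=(1+tZ')A .$$
The constant terms give $A^0=C^0$, and hence $A^0_{ji}=0$ for distinct $i,j\ge1$. Moreover, $A_{0i}=C_{0i}=0$ for $i\ge1$. The coefficient of $t$ in the block $(0,i)$ now gives $C^0_{00}\bar z_i=\bar z'_iC^0_{ii}$, as required.
\end{proof}

\begin{proposition}\label{terminate}
Let $\Sigma$ be a stage and $d\geq1$. Then either there is a wild family as in Lemma \ref{critical}, or the objects of size at most $d$ covered by $\Sigma$ are covered by finitely many terminal stages, which cover only objects covered by $\Sigma$.
\end{proposition}
\begin{proof}
The norms of the $V$ with $|P_V|\le d$ are bounded. So it suffices to treat the objects $X(V,\beta)$ with $|P_V|\le d$ and $\|V\|\le n$, for all stages at once. We use induction on $n$, and then on the number of points. The objects with some $V_c=0$ are covered by the stage with $c$ deleted. We may therefore assume that all $V_c\ne0$, and also that $D\neq0$.

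Choose a block by Lemma \ref{block}. If it is critical, apply Lemma \ref{critical}. If $a$ and $b$ are discrete, then $\bar S_{ab}=k$, and one of the cases (a)--(c) of Proposition \ref{reduce} lowers the norm. Otherwise, $I$ becomes the unit ideal after removing finitely many eigenvalues. If $V$ has one of them, case (d) lowers the norm. If it has none, the object is covered by the localized stage, and there case (a) lowers the norm.
\end{proof}

\begin{theorem}\label{main}
Every matrix problem over $\O$ is either tame or wild, and not both.
\end{theorem}
\begin{proof}
Apply Proposition \ref{terminate} to the stage of Example \ref{initial}. An indecomposable object covered by a terminal stage is isomorphic to $X_a(J_r(\lambda))$ for a rational point $a$, or to $X_a(\O)$ for a discrete one. The latter is a member of a constant family. Hence the problem is tame or wild, and it is not both by Lemma \ref{count}.
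\end{proof}

\begin{theorem}\label{orders}
Each of the following categories is either tame or wild, and not both:
\begin{itemize}
\item[(a)] the finitely generated modules over an $\O$-algebra $\Lambda$ of finite length;
\item[(b)] the lattices over an $\O$-order $\Lambda$ in a separable $K$-algebra.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemma \ref{count}, it suffices to show that one of the alternatives holds.

(a) Consider the problem of Example \ref{bipartite} with $\Gamma_1=\Gamma_2=\Lambda$ and $B=\rad\Lambda$. Its objects are the maps $P_1\to\rad P_2$. Each is the direct sum of a minimal presentation of its cokernel and an object $Q\to0$. Cokernels of families are families, so tameness passes to $\Lambda$.

If the problem is wild, take a wild family $F$. Its indecomposable members have unbounded size, so $P_2\ne0$. The cokernel of $F(M)$ then determines $\rk M$, hence both projectives, and hence $F(M)$. It is indecomposable when $F(M)$ is. Thus $\Lambda$ is wild.\\

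(b) Choose a maximal order $\Omega\supseteq\Lambda$ and $m\geq1$ with $\pi^m\Omega\subseteq\Lambda$. Recall that $\Omega$-lattices are projective. Take $\Gamma_1=\Lambda/\pi^m$ and $\Gamma_2=B=\Omega/\pi^m$. The objects are the $\Lambda$-linear maps $w:Q\to L/\pi^mL$, where $Q$ is a projective $\Gamma_1$-module and $L$ is an $\Omega$-lattice. Let $\Phi(w)\subseteq L$ be the preimage of $w(Q)$. We call $w$ \emph{generating} if $\Phi(w)\Omega=L$.

Every $\Lambda$-lattice $Y$ equals $\Phi(w)$ for a generating $w$ whose size is bounded in terms of $\rk Y$: take $L=Y\Omega$ and a projective cover of $Y/\pi^mL$. Any generating object with $\Phi(w)\cong Y$ is the direct sum of this one and an object $Q\to0$. Also, $\Phi$ sends families to families. As in (a), it therefore suffices to find either a wild family of generating objects or, for each $d$, finitely many terminal stages which cover all generating objects of size at most $d$.

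Let $B_1=\rad B$, and call the image of an object in the problem $(\Gamma,B/B_1)$ its \emph{truncation}. Since $\Omega/\rad\Omega$ is semisimple, an object is generating if and only if its truncation has no summand of the form $0\to L$ with $L$ indecomposable. Such a summand has size one. Apply Proposition \ref{terminate} to the initial stage of $(\Gamma,B/B_1)$.

Suppose that we get a wild family. Lift it arbitrarily to $(\Gamma,B)$. A morphism of objects is also a morphism of their truncations, so the lifted family is wild. Its members are generating, since their truncations have no summand of size one.

Otherwise, we get finitely many terminal stages $(R,X,N,0)$. By (S1) and (S3), $X_a(J)$ is indecomposable for each indecomposable $J$. Delete the points at which the projective $Q$ is zero. The remaining stages cover the truncations of all generating objects of size at most $d$, and only truncations of generating objects. Lift each $X$ to a family $\tilde X$ for $(\Gamma,B)$, and put $D_{ab}=B_1(P_a,P_b)\otimes S_{ab}$. Then $(R,\tilde X,N,D)$ is a stage: conditions (S1)--(S3) are inherited, and (S4) follows as in Example \ref{initial}. These stages cover all generating objects of size at most $d$, and only generating objects. A second application of Proposition \ref{terminate} completes the proof.
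\end{proof}

By Cohen's structure theorem, part (a) applies to every Artin algebra over a commutative local artinian ring with algebraically closed residue field.

\section{Applications to representations of posets}\label{posets}
By Theorem \ref{main} and Lemma \ref{count}, a matrix problem is tame if and only if $\iota(P)\le|P|$ for all $P$. This allows us to compare $\O$ with $k[[t]]$.

\begin{lemma}\label{degenerate}
Consider finitely many unknowns $\xi_i\in\pi^{e_i}\O/\pi^m\O$, with $e_i\geq0$, and a system of congruences of the form $\sum\pm\xi_i\xi_j\equiv0\pmod{\pi^{m'}}$, with $m'\le m$. The dimension of its set of solutions is at most the dimension of the set of solutions of the same system over $k[[t]]$.
\end{lemma}
\begin{proof}
Let $\xi_{i,s}$ be the digit of $\xi_i$ at $\pi^s$, and give it weight $s+1$. The digit of $\sum\pm\xi_i\xi_j$ at $\pi^l$ is
$$\sum\pm\sum_{s+s'=l}\xi_{i,s}\,\xi_{j,s'}+\Theta,$$
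where the carry $\Theta$ is a polynomial in $p$-power roots of the products $\xi_{i,s}\xi_{j,s'}$ with $s+s'<l$. It is homogeneous of degree one in these products, because multiplication by $[c]$ multiplies all digits by $c$. So its monomials have weight less than $l+2$. The first sum is homogeneous of weight $l+2$, and it is the corresponding equation over $k[[t]]$.

After raising to a power of $p$, we see that the initial ideal of the solution set over $\O$ contains a power of each equation over $k[[t]]$. Passing to the initial ideal for positive weights preserves dimension.
\end{proof}

Birkhoff's problem asks for the representations of the one-point poset over $\O/\pi^m$, that is, for the pairs $A'\subseteq A$ of finitely generated $\O/\pi^m$-modules. Up to summands $Q\to0$, it is the matrix problem whose objects are the maps $w:Q\to A$ with $Q$ free over $\O/\pi^m$. Here $B=\bigoplus_{i\le m}\O/\pi^i$ and $\Gamma=\O/\pi^m\times\End B$.

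\begin{corollary}\label{birkhoff}
Birkhoff's problem for $m=6$ is tame over every $\O$.
\end{corollary}
\begin{proof}
Identify $\O/\pi^i$ with $\pi^{m-i}\O/\pi^m\O$. Then a map $\O/\pi^i\to\O/\pi^j$ is multiplication by an element of $\pi^{\max(0,i-j)}\O$. Hence the equation $fw=wf$ has the form considered in Lemma \ref{degenerate}. Taking the entries of $f$ modulo $\pi^m$ adds the same number of free digits over $\O$ and over $k[[t]]$. Thus $\iota(P)$ over $\O$ is at most $\iota(P)$ over $k[[t]]$. The latter is at most $|P|$, since the problem over $k[t]/t^6$ is tame by \cite{RS08}.
\end{proof}

A basic \emph{tiled order} $\Lambda\subset M_n(K)$ is given by integers $e_{ij}$ with $e_{ii}=0$, $e_{ij}+e_{jl}\ge e_{il}$, and $e_{ij}+e_{ji}>0$ for $i\ne j$. Its lattices are the tuples $(L_1,\dots,L_n)$ of full $\O$-lattices in a $K$-vector space such that $\pi^{e_{ij}}L_j\subseteq L_i$. Following \cite{ZK}, we associate to $\Lambda$ the poset
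$$\P(\Lambda)=\{1,\dots,n\}\times\mathbb Z,\qquad (j,s)\preceq(i,s')\iff s'-s\ge e_{ij}.$$
For $x=(i,s)$, put $L_x=\pi^{-s}L_i$. Then $y\preceq x$ implies $L_y\subseteq L_x$.

We write $(n_1,\dots,n_r)$ for a disjoint union of chains, and $\mathsf N$ for the zigzag with four points. We need the following known results.
\begin{itemize}
\item[(i)] \cite{Naz} A finite poset is tame over $k$ if it has no full subposet $(1,1,1,1,1)$, $(1,1,1,2)$, $(2,2,3)$, $(1,3,4)$, $(1,2,6)$ or $(\mathsf N,5)$. We call these the \emph{Nazarova posets}.
\item[(ii)] \cite[Chapter 15]{Sim92} Each of the posets $(1,1,1,1)$, $(2,2,2)$, $(1,3,3)$, $(1,2,5)$ and $(\mathsf N,4)$ has a one-parameter family of representations $W^\lambda$ by nonzero subspaces, with $\End W^\lambda=k$ and $\Hom(W^\lambda,W^\mu)=0$ for $\lambda\ne\mu$.
\item[(iii)] \cite{DO}, see also \cite{Dr01}. Tameness descends along Galois coverings with torsion-free group. In particular, a $\mathbb Z$-graded matrix problem over $k$ is tame if its graded objects, in every finite range of degrees, form a tame problem.
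\end{itemize}

\begin{theorem}\label{tiled}
A tiled order $\Lambda$ over $\O$ is tame if $\P(\Lambda)$ contains no Nazarova poset as a full subposet, and it is wild otherwise.
\end{theorem}
\begin{proof}
Suppose first that there is no Nazarova subposet. After conjugating $\Lambda$, we may assume that $e_{1j}=0$ for all $j$. Then all $e_{ij}\ge0$, and $\pi^{e_{i1}}L_1\subseteq L_i\subseteq L_1$. Consider the matrix problem whose objects are tuples of $r\times d_i$ matrices $w_i$ over $\O/\pi^{e_{i1}}$, for $2\le i\le n$. Its morphisms consist of a matrix $g$ over $\O$ and matrices $c_{ji}$ over $\pi^{e_{ij}}\O$, taken modulo a large power of $\pi$, such that
$$gw_i\equiv\sum_jw'_jc_{ji}\pmod{\pi^{e_{i1}}}.$$
An object gives the lattice with $L_1=\O^r$ and $L_i=\pi^{e_{i1}}L_1+\sum_j\pi^{e_{ij}}w_j\O^{d_j}$. Every lattice arises in this way. By the uniqueness of projective covers, the lattice determines the object up to summands with $r=0$.

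Over $k[[t]]$, this problem is graded by $\deg t=1$. Its graded objects correspond in the same way to graded lattices, that is, to representations of $\P(\Lambda)$ by subspaces. In a finite range of degrees only a finite subposet is involved, and it is tame by (i). By (iii), the problem over $k[[t]]$ is tame. Lemma \ref{degenerate} gives $\iota(P)\le|P|$ over $\O$. Hence the problem over $\O$ is tame, and so is $\Lambda$.\\

Now let $\mathcal S\subseteq\P(\Lambda)$ be a Nazarova poset. It is obtained from a poset in (ii) by adding a point $z$, which is either isolated or the bottom of a chain component. For $\lambda\ne\mu$, extend $W^\lambda\oplus W^\mu$ to a representation $W$ of $\mathcal S$ on $k^r$ by choosing for $W_z$ a line which projects nontrivially to both summands. If $z$ is not isolated, this line is taken inside the subspace at the point covering $z$. By (ii), $\End W=k$, and there are no nonzero morphisms between such representations for different sets $\{\lambda,\mu\}$.

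The Hasse diagram of $\mathcal S$ is a forest. So we can lift the subspaces $W_x$, one at a time, to direct summands $\tilde W_x\subseteq\O^r$ with $\tilde W_y\subseteq\tilde W_x$ for $y\preceq x$. For a fixed large $m$, define a $\Lambda$-lattice $L$ by
$$L_i=\pi^{m+e_{i1}}\O^r+\sum_{y=(j,s)\in\mathcal S}\pi^{e_{ij}+s}\,\tilde W_y .$$
For $x\in\mathcal S$, the exponent of $\pi$ in front of $\tilde W_y$ in $L_x$ is positive unless $y\preceq x$, and it is zero for $y=x$. Hence $\tilde W_x\subseteq L_x\subseteq K\tilde W_x+\pi\O^r$, and $L_x\cap\O^r$ has image $W_x$ in $k^r$. If $x$ is minimal in $\mathcal S$, then $L_x\subseteq\O^r$.

Let $g:L\to L'$ be a morphism between two such lattices which does not lie in $\pi M_r(\O)$. Choose $j\ge0$ such that $\pi^jg$ is integral and nonzero modulo $\pi$. Its reduction is a nonzero morphism $W\to W'$, so $\{\lambda,\mu\}=\{\lambda',\mu'\}$. This applies to an isomorphism or to its inverse, and therefore $L$ determines $\{\lambda,\mu\}$. If $L=L'$, the reduction is a nonzero scalar. In that case $j=0$, because otherwise it would annihilate $W_x$ for a minimal $x$. Thus $\End L\subseteq\O+\pi M_r(\O)$, and $L$ is indecomposable.

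If $\Lambda$ were tame, these lattices would belong to finitely many one-parameter families. The relation between $(\lambda,\mu)$ and the parameter of such a family is constructible, and each value of the parameter is related to at most two pairs. This is impossible, since the pairs form a set of dimension two. By Theorem \ref{orders}, $\Lambda$ is wild.
\end{proof}

In particular, whether a tiled order is tame or wild depends only on its exponents $e_{ij}$. This applies, for instance, to the orders which define the Grassmannian cluster categories of \cite{JKS}, with $\mathbb C[[t]]$ replaced by any $\O$.

\begin{thebibliography}{99}
\bibitem{Bir} G. Birkhoff, \emph{Subgroups of abelian groups}, Proc. London Math. Soc. (2) \textbf{38} (1935), 385--401.
\bibitem{BSS} G. Bravo Rios, R. Schiffler and R.-J. Serna, \emph{A geometric realization of socle-projective categories for posets of type $\mathbb D$}, arXiv:2609.25174.
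\bibitem{CB88} W. Crawley-Boevey, \emph{On tame algebras and bocses}, Proc. London Math. Soc. (3) \textbf{56} (1988), 451--483.
\bibitem{CB93} W. Crawley-Boevey, \emph{Matrix reductions for artinian rings, and an application to rings of finite representation type}, J. Algebra \textbf{157} (1993), 1--25.
\bibitem{CR} C. W. Curtis and I. Reiner, \emph{Methods of representation theory I}, Wiley, 1981.
\bibitem{Die} E. Dieterich, \emph{Group rings of wild representation type}, Math. Ann. \textbf{266} (1983), 1--22.
\bibitem{Dr80} Yu. A. Drozd, \emph{Tame and wild matrix problems}, Representation theory II, Lecture Notes in Math. 832, Springer, 1980, 242--258.
\bibitem{Dr01} Yu. A. Drozd, \emph{Reduction algorithm and representations of boxes and algebras}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{23} (2001), 97--125.
\bibitem{DG} Yu. A. Drozd and G.-M. Greuel, \emph{Tame-wild dichotomy for Cohen--Macaulay modules}, Math. Ann. \textbf{294} (1992), 387--394.
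\bibitem{DO} Yu. A. Drozd and S. A. Ovsienko, \emph{Coverings of tame boxes}, preprint, Max-Planck-Institut f\"ur Mathematik, Bonn, 2000.
\bibitem{GNRSV} P. Gabriel, L. A. Nazarova, A. V. Roiter, V. V. Sergeichuk and D. Vossieck, \emph{Tame and wild subspace problems}, Ukrainian Math. J. \textbf{45} (1993), 335--372.
\bibitem{GKKP} N. Gao, J. K\"ulshammer, S. Kvamme and C. Psaroudakis, \emph{A functorial approach to monomorphism categories II: Indecomposables}, Proc. London Math. Soc. (3) \textbf{129} (2024).
\bibitem{Gei} C. Geiss, \emph{On degenerations of tame and wild algebras}, Arch. Math. \textbf{64} (1995), 11--16.
\bibitem{GR} E. L. Green and I. Reiner, \emph{Integral representations and diagrams}, Michigan Math. J. \textbf{25} (1978), 53--84.
\bibitem{Gre} M. J. Greenberg, \emph{Schemata over local rings}, Ann. of Math. (2) \textbf{73} (1961), 624--648.
\bibitem{JKS} B. T. Jensen, A. King and X. Su, \emph{A categorification of Grassmannian cluster algebras}, Proc. London Math. Soc. (3) \textbf{113} (2016), 185--212.
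\bibitem{Naz} L. A. Nazarova, \emph{Partially ordered sets of infinite type}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{39} (1975), 963--991.
\bibitem{NR} L. A. Nazarova and A. V. Roiter, \emph{Representations of partially ordered sets}, Zap. Nauchn. Sem. LOMI \textbf{28} (1972), 5--31.
\bibitem{RS06} C. M. Ringel and M. Schmidmeier, \emph{Submodule categories of wild representation type}, J. Pure Appl. Algebra \textbf{205} (2006), 412--422.
\bibitem{RS08} C. M. Ringel and M. Schmidmeier, \emph{Invariant subspaces of nilpotent linear operators I}, J. Reine Angew. Math. \textbf{614} (2008), 1--52.
\bibitem{SS} R. Schiffler and R.-J. Serna, \emph{A geometric realization of socle-projective categories for posets of type $\mathbb A$}, J. Pure Appl. Algebra \textbf{224} (2020), 106436.
\bibitem{Ser} V. V. Sergeichuk, \emph{Canonical matrices for linear matrix problems}, Linear Algebra Appl. \textbf{317} (2000), 53--102.
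\bibitem{Sim92} D. Simson, \emph{Linear representations of partially ordered sets and vector space categories}, Gordon and Breach, 1992.
\bibitem{Sim93} D. Simson, \emph{Posets of finite prinjective type and a class of orders}, J. Pure Appl. Algebra \textbf{90} (1993), 77--103.
\bibitem{Sim00} D. Simson, \emph{A reduced Tits quadratic form and tameness of three-partite subamalgams of tiled orders}, Trans. Amer. Math. Soc. \textbf{352} (2000), 4843--4875.
\bibitem{ZK} A. G. Zavadskij and V. V. Kirichenko, \emph{Semimaximal rings of finite type}, Mat. Sb. \textbf{103} (1977), 323--345.
\end{thebibliography}
\end{document}
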